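\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sx}{\mathsf{x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Quantizing smooth plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topological recursion quantizes every smooth affine plane curve, of any genus and with any ramification. For suitable theta characteristics, the non-perturbative wave-function is annihilated by a quantization of the curve that is polynomial at each order in $\hbar$. Smoothness is necessary. Under a non-degeneracy condition at infinity, the corrections lie in an explicit finite-dimensional space, and conversely the WKB solution of every operator of this form is a non-perturbative wave-function. The same results hold for difference operators. For Weierstrass curves we prove the conjecture of Bouchard, Chidambaram and Dauphinee to all orders, with sharp degree bounds.
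\end{abstract}

\maketitle

\section{Introduction}

From a plane curve $P(x,y)=0$, the topological recursion of Eynard and Orantin \cite{EO} produces multi-differentials $W_{g,n}$, which can be assembled into a WKB series $\psi$ called the wave-function. The quantum curve conjecture predicts that, with $\hat x=x$ and $\hat y=\hbar\, d/dx$,
\begin{equation}\label{eq:intro}
\Big(P(\hat x,\hat y)+\sum_{n\ge1}\hbar^nP_n(\hat x,\hat y)\Big)\psi=0
\end{equation}
for some \emph{polynomials} $P_n$. As in \cite{BCD}, we call the operator a quantum curve if moreover the $P_n$ have smaller degree in $y$ than $P$. Polynomiality is the demanding part of the statement, since it excludes both poles at the branch points and apparent singularities.

Bouchard and Eynard \cite{BE2} proved the conjecture for smooth affine curves whose Newton polygon has no interior point. These curves have genus zero. In positive genus $\psi$ must be completed by theta functions \cite{EM,BoE}. Bouchard, Chidambaram and Dauphinee \cite{BCD} computed the resulting non-perturbative wave-function for $y^2=4(x^3-1)$ and verified \eqref{eq:intro} up to order $\hbar^5$. They conjectured that it holds to all orders, with specific bounds on the degrees. They also asked what happens for other Weierstrass curves and in higher genus, and whether the recursion can reconstruct the WKB solution of the operator with no corrections at all.

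Two kinds of results have been obtained since. Iwaki \cite{Iw} showed that for Weierstrass curves the non-perturbative wave-function solves the Lax equation of Painlev\'e I. This was extended to hyperelliptic curves in \cite{MO,EG}, and to generic curves with simple ramification in \cite{EGMO}; the related KP integrability was proved in \cite{ABDKS2}. The scalar operators in these works have rational coefficients, with apparent singularities. More recently, Guo and Zhang \cite{GZ} conjectured that at a distinguished zero of the non-perturbative partition function the operator is the Weyl quantization of $P$, with corrections to finitely many coefficients. They proved this for Weierstrass curves and for the genus one mirror curves of local toric weak del Pezzo surfaces. In higher genus they leave open which zero should be chosen, and they point out that the wave-function may vanish identically there. See also \cite{HS2} for the curve of the figure-eight knot.

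In this paper we treat curves of arbitrary genus $\hat g$, degree and ramification. We integrate the $W_{g,n}$ from a base divisor, as in \cite{BE2}, and we choose it to contain a non-special divisor of degree $\hat g$. This keeps the wave-function from vanishing, and it gives exactly $\hat g$ equations for the argument of the theta function. Our results are the following.
\begin{enumerate}
\item Equation \eqref{eq:intro} holds for \emph{every} smooth affine curve, and the operator is a quantum curve when $P$ is monic in $y$ (Theorem \ref{t:exist}). It fails for every singular curve, as long as the base divisor avoids the singularities (Proposition \ref{p:sing}).
\item If the curve is non-degenerate at infinity, in the sense of Definition \ref{d:tame}, then the operator is the Weyl quantization of $P+\hbar Q$, where the coefficients of $Q$ lie in a space $V$ isomorphic to the space of logarithmic differentials on the curve (Theorem \ref{t:newton}).
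\item Conversely, the WKB solution of every such operator, including the one with $Q=0$, is a non-perturbative wave-function. Its theta characteristics are the quantum periods (Theorem \ref{t:wkb}). A special case is the quantum curve conjecture of \cite{GZ} in all genera, with a base divisor in place of their base point (Corollary \ref{c:can}).
\item The conjecture of \cite{BCD} holds, and extends to all Weierstrass curves. The infinitely many corrections sum to a closed form, and the conjectured degree bounds are attained (Theorem \ref{t:wei}).
\item The existence statement in (1), as well as (2) and (3), also hold for curves in $\C^*\times\C^*$, such as mirror curves of any genus (Theorem \ref{t:toric}).
\end{enumerate}

The main step is local. We show that near each ramification point the formal Fourier transform of the wave-function has no poles. The proof uses a local version of the Knizhnik--Zamolodchikov type equations of \cite{BE2,EGMO}. Fourier transforms of wave-functions have been used before, in connection with the $x$--$y$ duality \cite{ABDKS1,We,HS1}. The global input is that the non-perturbative wave-function has constant monodromy, as in \cite{Iw,MO,EG,EGMO}. The idea of specializing at a zero of the partition function is taken from \cite{GZ}. All series in $\hbar$ are formal.

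\subsection*{Outline}
Section \ref{s:back} collects the background. In Section \ref{s:wave} we define the wave-function and select its characteristics. Section \ref{s:local} contains the local analysis, and Section \ref{s:qc} the general theorems. Section \ref{s:wei} deals with Weierstrass curves and Section \ref{s:toric} with difference operators. Section \ref{s:conc} lists what remains open.

\section{Topological recursion on plane curves}\label{s:back}

\subsection{Spectral curve}
Let $P\in\C[x,y]$ be irreducible, depend on both variables, and have degree $d$ in $y$. We call $P$ \emph{monic} if the coefficient of $y^d$ is constant. Let $C=\{P=0\}\subset\C^2$, and let $\Sigma$ be the associated compact Riemann surface, of genus $\hat g$. Except in Proposition \ref{p:sing}, we assume that $C$ is smooth.

Let $\cP=\Sigma\setminus C$ be the set of \emph{punctures}, and $R$ the set of zeros of $dx$ on $C$. By smoothness, $y$ is a local coordinate at each point of $R$, and
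\[
\eta=\frac{dx}{P_y}=-\frac{dy}{P_x}
\]
has neither zeros nor poles on $C$. We write $S=\int y\,dx$.

\subsection{Geometric objects}
Fix a symplectic basis of cycles $\cA_j,\cB_j$ that cut $\Sigma$ into a polygon and avoid all the marked points used below. Paths of integration lie in this polygon. Let $v=(v_1,\dots,v_{\hat g})$ be the normalized holomorphic differentials, $\tau$ the period matrix, $B$ the normalized bidifferential of the second kind, and $E$ the prime form. We use the following standard facts \cite{Fay}:
\begin{equation}\label{eq:B}
\oint_{\cA_j}B=0,\qquad \oint_{\cB_j}B=2\pi i\,v_j,\qquad \int_q^zB(\cdot,w)=d_w\log\frac{E(w,z)}{E(w,q)}.
\end{equation}
In any local coordinate, $E(w,z)=\pm(w-z)\big(1+O((w-z)^2)\big)$. Up to sign, $E(z,q)$ is invariant along $\cA_j$ and is multiplied by $\exp(-i\pi\tau_{jj}-2\pi i\int_q^zv_j)$ along $\cB_j$.

An effective divisor $N$ of degree $\hat g$ is \emph{non-special} if $h^0(N)=1$, which is the generic case. By Riemann's theorem, such an $N$ is the zero divisor of $z\mapsto\theta(\int^zv-e)$ for some $e\in\C^{\hat g}$.

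\subsection{Topological recursion}
We use the recursion of \cite{EO}, in the form of \cite{BE1} when the ramification is not simple. The initial data are $W_{0,1}=y\,dx$ and $W_{0,2}=B$, and residues are taken at the points of $R$. We need only two properties of its output.

For a finite set of points $I$ and for $\mathbf z=\{z_1,\dots,z_n\}$, put
\[
\cE(I;\mathbf z)=\sum\ \prod_j\ \sum_{g\ge0}\hbar^{2g-2+|I_j|+|\mathbf z_j|}\,\frac{W_{g,|I_j|+|\mathbf z_j|}(I_j,\mathbf z_j)}{\prod_{w\in I_j}dx(w)}.
\]
The first sum is over the partitions of $I$ into non-empty blocks $I_j$, and over all ways of distributing $\mathbf z$ among the blocks. If $x$ has local degree $r$ at $a\in R$, let $\mathfrak f(\xi)$ be the set of $r$ points near $a$ at which $x=\xi$.

\begin{thm}[\cite{BBCCN}; see also {\cite[Section 2]{BBCKS}}]\label{t:loop}
\leavevmode
\begin{enumerate}
\item For $2g-2+n>0$, $W_{g,n}$ is symmetric. It is a finite sum of products of meromorphic one-forms that have poles only in $R$, no residues and no $\cA$-periods.
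\item (Loop equations.) For $a\in R$ and $1\le l\le r$, the sum of $\cE(I;\mathbf z)$ over all $I\subset\mathfrak f(\xi)$ with $|I|=l$ is holomorphic at $\xi=x(a)$.
\end{enumerate}
\end{thm}

In the notation of those papers, we are in the case $s=r+1$ at every point of $R$, because $dy\neq0$ there.

\subsection{Quantum curve}
For $F\in\C[x,y][[\hbar]]$, let $\widehat F$ be the Weyl ordered operator, in which each monomial is averaged over all orderings of $\hat x$ and $\hat y$. Its normal ordered symbol is $\exp(\frac\hbar2\partial_x\partial_y)F$.

\begin{defn}
A \emph{polynomial quantization} of $P$ is an operator $\widehat H$ with
\[
H=P+\hbar Q,\qquad Q=\sum_{m\ge0}\hbar^mQ_m,\qquad Q_m\in\C[x,y].
\]
It is a \emph{quantum curve} if $\deg_yQ_m\le d-1$ for all $m$.
\end{defn}

Passing to normal ordering shows that this agrees with the definition of a quantum curve in \cite{BCD}.

Let $\chi=e^{S/\hbar}f$, where $f=f_0+\hbar f_1+\cdots$ and $f_0\not\equiv0$. Put
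\[
\varpi=d\log f=\sum_{m\ge0}\hbar^m\varpi_m,\qquad t=\varpi/dx .
\]
Conjugation by $\chi$ turns $\hat y$ into $y+\hbar(\partial_x+t)$. Hence, for $F\in\C[x,y]$,
\begin{equation}\label{eq:symbol}
\frac{\widehat F\chi}{\chi}=F+\hbar\Big(F_y\,t+\frac12\frac{dF_y}{dx}\Big)+O(\hbar^2),
\end{equation}
where $d/dx$ is the derivative along $C$. The equation $\widehat H\chi=0$ is therefore equivalent to a recursion of the form
\begin{equation}\label{eq:wkb}
\begin{aligned}
\varpi_0&=-\tfrac12\,d\log P_y-Q_0\eta,\\
\varpi_m&=-Q_m\eta+(\text{a form determined by }P,Q_0,\dots,Q_{m-1}).
\end{aligned}
\end{equation}
Its solution defines the \emph{WKB solution} of $\widehat H$, up to a constant factor. The forms $\varpi_m$ are meromorphic on $\Sigma$ and holomorphic on $C\setminus R$.

\section{Non-perturbative wave-function}\label{s:wave}

\subsection{Definition}
Fix a non-special effective divisor $N$ of degree $\hat g$, disjoint from $R$. It may contain punctures. Our \emph{data} are characteristics $\mu,\nu\in\C^{\hat g}[[\hbar]]$, and weights $\alpha_p\in\C[[\hbar]]$, $p\in\cP$, with $\sum_p\alpha_p=1-\hat g$. We denote their coefficients by $\mu_m,\nu_m,\alpha_{p,m}$. The base divisor
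\[
D_0=N+\sum_{p\in\cP}\alpha_p[p]=\sum_qn_q[q]
\]
has degree one. We write $\int_D=\sum_qn_q\int_q^z$.

\begin{defn}
The \emph{non-perturbative wave-function} is
\begin{equation}\label{eq:psi}
\psi(z)=\frac{e^{S(z)/\hbar}}{\sqrt{dx(z)}\,\prod_qE(z,q)^{n_q}}\ \Xi(z),
\end{equation}
where
\begin{multline}\label{eq:Xi}
\Xi(z)=\sum_{k\in\Z^{\hat g}+\mu}e^{\,i\pi k\cdot\tau k+2\pi i\,k\cdot(\nu+\int_Dv)}\\
\times\exp\Bigg(\sum_{\substack{n\ge1\\ 2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\Big(\int_D+\sum_jk_j\oint_{\cB_j}\Big)^{\otimes n}W_{g,n}\Bigg).
\end{multline}
\end{defn}

We expand $\Xi=\sum_m\hbar^m\Xi_m$. At each order the sum over $k$ converges locally uniformly away from $R$, and gives finitely many derivatives of a theta function. The $\Xi_m$ are meromorphic on the universal cover of $\Sigma$, with poles only over $R$. The leading term $\Xi_0$ is the theta function with characteristics $(\mu_0,\nu_0)$, evaluated at $\int_Dv|_{\hbar=0}$.

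When $D_0$ is a point, \eqref{eq:psi} is the wave-function of \cite{BoE,BCD}, up to a factor independent of $z$. Those papers shift the argument of the theta function by a vector $\zeta_\hbar$ proportional to $1/\hbar$. We have absorbed this shift into $\nu$, which we treat as a free parameter as in \cite{Iw,GZ}. The quantization condition imposed in \cite{BCD} is $\zeta_\hbar=0$.

\subsection{Monodromy}

\begin{lem}\label{l:mono}
The series $f=e^{-S/\hbar}\psi$ is multiplied by $\pm e^{2\pi i\mu^j}$ along $\cA_j$ and by $\pm e^{-2\pi i\nu^j}$ along $\cB_j$, where $\mu^j,\nu^j$ are the components of $\mu,\nu$. The signs do not depend on $D_0$, $\mu$ or $\nu$.
\end{lem}

\begin{proof}
Fix a point $o$. By \eqref{eq:B},
\[
d\log\prod_qE(z,q)^{n_q}=d\log E(z,o)+\sum_qn_q\int_o^qB(\cdot,z).
\]
Hence, up to signs that come from $E(z,o)\sqrt{dx}$, the factor $f/\Xi$ is invariant along $\cA_j$ and is multiplied by $\exp(i\pi\tau_{jj}+2\pi i\int_Dv_j)$ along $\cB_j$.

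Along $\cA_j$, the correlators in \eqref{eq:Xi} have no periods, so each term is multiplied by $e^{2\pi ik_j}=e^{2\pi i\mu^j}$. Along $\cB_j$, the functional $\int_D$ becomes $\int_D+\oint_{\cB_j}$. Together with the factor above, this turns the term indexed by $k$ into $e^{-2\pi i\nu^j}$ times the term in which $k_j$ is increased by one.
\end{proof}

Consequently, if $\Xi_0\not\equiv0$, the coefficients of $\varpi=d\log f$ are single-valued meromorphic forms on $\Sigma$, and
\begin{equation}\label{eq:periods}
\oint_{\cA_j}\varpi\in2\pi i\mu^j+\pi i\Z,\qquad \oint_{\cB_j}\varpi\in-2\pi i\nu^j+\pi i\Z.
\end{equation}

\subsection{Canonical characteristics}

\begin{defn}
The data are \emph{adapted} if the zero divisor of $\Xi_0$ is $N$. They are \emph{canonical} if in addition every $\Xi_m$ vanishes on $N$, with multiplicities.
\end{defn}

For canonical data, $\Xi/\Xi_0$ has no poles outside $R$. Then $\varpi$ is holomorphic on $C\setminus R$ and has at most simple poles at the punctures, with
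\begin{equation}\label{eq:res}
\Res_p\varpi=-\alpha_p-\tfrac12\ord_pdx .
\end{equation}

\begin{lem}\label{l:can}
For all $\alpha$ and $\mu$ there is a $\nu_0$ for which the data are adapted. Each such $\nu_0$ extends uniquely to a series $\nu$ for which they are canonical. The coefficient $\nu_m$ depends only on $\nu_0$ and on $\alpha,\mu$ modulo $\hbar^{m+1}$.
\end{lem}

\begin{proof}
Up to a nowhere vanishing factor, $\Xi_0$ equals $\theta(\int_Dv|_{\hbar=0}+\nu_0+\tau\mu_0)$. So the first claim is Riemann's theorem.

For $m\ge1$, $\Xi_m$ is the sum of $\nu_m\cdot\partial_{\nu_0}\Xi_0$ and of terms that involve $\nu$ only through $\nu_0,\dots,\nu_{m-1}$. Vanishing on $N$ amounts to $\hat g$ linear conditions. It thus suffices to show that $c\cdot\partial_{\nu_0}\Xi_0$ vanishes on $N$ only if $c=0$. If it does vanish, then $h=c\cdot\partial_{\nu_0}\log\Xi_0$ is holomorphic on the universal cover. By Lemma \ref{l:mono}, $dh$ is a holomorphic differential on $\Sigma$ with zero $\cA$-periods and with $\cB$-periods $-2\pi ic$. Hence $dh=0$ and $c=0$.
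\end{proof}

\section{Regularity at the ramification points}\label{s:local}

In this section the data are arbitrary. Fix $a\in R$, at which $x$ has local degree $r$. Let $U$ be a small disc around $a$ on which $y$ is a coordinate, and which meets neither the cycles, nor $D_0$, nor the rest of $R$. On $U$ we write $x=\sx(y)$.

\subsection{Fourier transform}
Let $\varphi$ be a power series in $\hbar$ whose coefficients are meromorphic germs at $a$. For $y\ne y(a)$, define by the formal Gaussian expansion at $\sigma=0$
\begin{align}
\cF\varphi&=\frac{e^{S/\hbar}}{\sqrt{2\pi\hbar}}\int\varphi(y+\sigma)\exp\Big(-\frac1\hbar\int_0^\sigma\big(\sx(y+s)-\sx(y)\big)ds\Big)d\sigma\notag\\
&=\frac{e^{S/\hbar}}{\sqrt{\sx'(y)}}\Big(\varphi+\sum_{m\ge1}\hbar^m\mathcal D_m\varphi\Big).\label{eq:F}
\end{align}
Each $\mathcal D_m$ is a differential operator in $y$ whose coefficients are meromorphic at $a$. So every series of the form $e^{S/\hbar}(\sx')^{-1/2}\times(\text{meromorphic})$ equals $\cF\varphi$ for a unique $\varphi$. The wave-function is of this form.

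In terms of $y'=y+\sigma$, the integrand is $\varphi(y')\exp\frac1\hbar\big(xy'-\int^{y'}\sx\big)$. Integration by parts and differentiation in $x$ give
\begin{equation}\label{eq:inter}
\hat x\,\cF\varphi=\cF\big((\sx-\hbar\partial_y)\varphi\big),\qquad \hat y\,\cF\varphi=\cF(y\varphi).
\end{equation}
For $\xi\ne x(a)$, multiplication by $(\xi-x)^{-1}$ therefore corresponds to the operator
\begin{equation}\label{eq:resolvent}
\sum_{m\ge0}\Big(\frac{-\hbar}{\xi-\sx}\,\partial_y\Big)^m\frac1{\xi-\sx},
\end{equation}
whose coefficients are holomorphic at $a$.

\begin{defn}
The series $\cF\varphi$ is \emph{regular at $a$} if all the coefficients of $\varphi$ are holomorphic at $a$.
\end{defn}

By \eqref{eq:inter}, the operators $\widehat F$ preserve regularity. Our goal is to show that $\psi$ is regular.

\subsection{Integrating the loop equations}
We need a larger family of wave-functions, one that is closed under insertion of points. For now let the $n_q$ be complex numbers. Let $\Lambda$ be the space of functionals on one-forms spanned by the $\oint_{\cB_j}$ and by the evaluations $\ev_w\colon\omega\mapsto(\omega/dx)(w)$, for $w\in U\setminus\{a\}$. For $\lambda\in\Lambda$, put $\ell=\int_D+\lambda$ and
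\[
\psi_\lambda(z)=\frac{e^{S/\hbar}}{\sqrt{dx}\,\prod_qE(z,q)^{n_q}}
\exp\Bigg(\Big(\int_D\otimes\,\lambda\Big)B+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\,\ell^{\otimes n}W_{g,n}\Bigg).
\]
For a non-empty set of points $I$, put
\[
\Omega(I)=\sum_{g,n\ge0}\frac{\hbar^{2g-2+|I|+n}}{n!}\ \frac{\ell^{\otimes n}W_{g,|I|+n}(I,\cdot)}{\prod_{w\in I}dx(w)}.
\]
Finally, put
\[
\cE(I)=\sum_{I=\sqcup I_j}\prod_j\Omega(I_j),\qquad \cL_l(\xi)=\sum_{I\subset\mathfrak f(\xi),\ |I|=l}\cE(I),\qquad \cL_0=1 .
\]
All of these depend on $z$ through $\ell$. Choose a circle $\gamma$ around $x(a)$ so small that it separates $x(a)$ from the values of $x$ at the points where $\lambda$ evaluates. We take $z\ne a$ with $x=x(z)$ inside $\gamma$.

\begin{lem}\label{l:KZ}
We have
\begin{equation}\label{eq:KZ}
\sum_{l=0}^r(-1)^l\,\partial_x^{\,r-l}\Big(\psi_\lambda\oint_\gamma\frac{\cL_l(\xi)}{\xi-x}\,\frac{d\xi}{2\pi i}\Big)=0 .
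\end{equation}
\end{lem}

\begin{proof}
Note that $\cE(I)=\sum_n\ell^{\otimes n}\cE(I;z_1,\dots,z_n)/n!$, and that the paths and points in $\ell$ avoid a neighbourhood of $a$. So Theorem \ref{t:loop} shows that $\cL_l$ is holomorphic at $\xi=x(a)$. The only other possible singularity inside $\gamma$ is at $\xi=x$, and it comes from the term $\int_DB(\cdot,w)$ in $\Omega(w)$. The contour integral in \eqref{eq:KZ} is therefore the constant term of the Laurent expansion of $\cL_l$ at $\xi=x$.

For $\xi$ near $x$, let $w_0\in\mathfrak f(\xi)$ be the point near $z$. From \eqref{eq:B}, the expansion of $E$ on the diagonal, and $\partial_x\ell=\ev_z$, we get
\[
\Omega(w_0)=\frac1{\xi-x}+\partial_x\log\psi_\lambda+O(\xi-x),\qquad \partial_x\Omega(I)=\Omega(I\cup\{z\}),
\]
where $I$ is held fixed and does not contain $z$. Let $T_l(x,\xi)$ be the sum of $\cE(I)$ over the subsets $I\subset\mathfrak f(\xi)\setminus\{w_0\}$ with $l$ elements. It is holomorphic at $\xi=x$, and $T_{-1}=T_r=0$. In each term of $\cL_l$, the point $w_0$ is absent, or forms a block by itself, or joins another block. These three cases give
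\[
\cL_l=T_l+\Big(\frac1{\xi-x}+\partial_x\log\psi_\lambda\Big)T_{l-1}+\partial_xT_{l-1}+O(\xi-x).
\]
The constant term is $T_l+(\partial_\xi+\partial_x+\partial_x\log\psi_\lambda)T_{l-1}$, evaluated at $\xi=x$. With $\Phi_l=\psi_\lambda T_l(x,x)$, this says that
\[
\psi_\lambda\oint_\gamma\frac{\cL_l(\xi)}{\xi-x}\,\frac{d\xi}{2\pi i}=\Phi_l+\partial_x\Phi_{l-1}.
\]
The sum \eqref{eq:KZ} now telescopes.
\end{proof}

\subsection{Regularity}

\begin{prop}\label{p:reg}
The wave-function $\psi$ is regular at every $a\in R$.
\end{prop}

\begin{proof}
We first prove that every $\psi_\lambda$ is regular. Define the insertion operators
\[
\delta_w\psi_\lambda=\frac{\partial}{\partial s}\psi_{\lambda+s\ev_w}\Big|_{s=0},\qquad \delta_J=\prod_{w\in J}\delta_w .
\]
Then $\Omega(I)-\delta_I\log\psi_\lambda$ does not depend on $z$. It equals $\hbar^{-1}y(w)+\lambda B(\cdot,w)/dx(w)$ if $I=\{w\}$, it equals $B(w,w')/dx(w)dx(w')$ if $I=\{w,w'\}$, and it vanishes if $|I|\geq3$. By the Fa\`a di Bruno formula, for $\xi\in\gamma$,
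\[
\hbar^l\cL_l(\xi)\,\psi_\lambda=e_l(\xi)\,\psi_\lambda+\hbar\sum_{J\subset\mathfrak f(\xi)}c_{l,J}(\xi)\,\delta_J\psi_\lambda .
\]
Here $e_l(\xi)$ is the $l$-th elementary symmetric function of the values of $y$ on $\mathfrak f(\xi)$, which is holomorphic inside $\gamma$. The $c_{l,J}$ are polynomials in $\hbar$ that do not depend on $z$. Multiplying \eqref{eq:KZ} by $\hbar^r$ gives
\begin{equation}\label{eq:local}
\sum_l(-1)^l\hat y^{\,r-l}e_l(\hat x)\,\psi_\lambda
=-\hbar\sum_l(-1)^l\hat y^{\,r-l}\oint_\gamma\sum_J\frac{c_{l,J}(\xi)}{\xi-\hat x}\,\delta_J\psi_\lambda\,\frac{d\xi}{2\pi i}.
\end{equation}

Write $\psi_\lambda=\cF\varphi_\lambda$ with $\varphi_\lambda=\sum_m\hbar^m\varphi_{\lambda,m}$. We transform \eqref{eq:local} using \eqref{eq:inter}, \eqref{eq:resolvent} and Cauchy's formula for $e_l(\hat x)$. All the resulting operators have coefficients holomorphic at $a$, and each is a multiplication operator modulo $\hbar$. The operator on the left has symbol
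\[
P_a(x,y)=\prod_{w\in\mathfrak f(x)}\big(y-y(w)\big),
\]
which vanishes on $C$. So it becomes $-\hbar\big(\partial_xP_a\cdot\partial_y+h_0\big)+O(\hbar^2)$, with $h_0$ a holomorphic function. Moreover $\partial_xP_a\neq0$ at $a$, because $P_a(x,y(a))$ has a simple zero at $x=x(a)$. The coefficient of $\hbar^{m+1}$ in \eqref{eq:local} thus reads
\begin{equation}\label{eq:transport}
\partial_xP_a\cdot\partial_y\varphi_{\lambda,m}=-h_0\,\varphi_{\lambda,m}+\oint_\gamma\sum_Jh_J(\xi,y)\,\delta_J\varphi_{\lambda,m}\,d\xi+\cdots .
\end{equation}
The $h_J$ are holomorphic at $a$. The dots stand for differential operators with holomorphic coefficients, applied to the $\delta_J\varphi_{\lambda,m'}$ with $m'<m$ and integrated over $\gamma$.

We argue by induction on $m$, for all $\lambda\in\Lambda$ at once. The Laurent coefficients of $\varphi_{\lambda,m}$ at $a$ depend holomorphically on the coefficients of $\lambda$. So a bound on the order of the pole that holds for all $\lambda$ also holds after applying $\delta_J$. In particular, the dots in \eqref{eq:transport} are holomorphic by the induction hypothesis. By Theorem \ref{t:loop}(1) and \eqref{eq:F}, the order of the pole of $\varphi_{\lambda,m}$ is bounded independently of $\lambda$. Let $M$ be its maximum, and suppose that $M\ge1$. If $\lambda$ attains the maximum, then the left side of \eqref{eq:transport} has a pole of order $M+1$, while the right side has a pole of order at most $M$. This contradiction shows that all the $\psi_\lambda$ are regular.

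Since the Laurent coefficients are holomorphic in $n_q$ and $\lambda$, we may substitute power series in $\hbar$ for these parameters. Finally, by \eqref{eq:B},
\[
\psi=\sum_ke^{\,i\pi k\cdot\tau k+2\pi ik\cdot\nu}\,\psi_{\lambda(k)},\qquad \lambda(k)=\sum_jk_j\oint_{\cB_j}.
\]
At each order in $\hbar$ this sum converges locally uniformly on $U\setminus\{a\}$. Hence $\psi$ is regular.
\end{proof}

\section{Quantum curves}\label{s:qc}

\subsection{Existence}

\begin{lem}\label{l:div}
Suppose that the data are canonical, or that they are adapted and $N$ is supported on $\cP$. If $F\in\C[x,y][[\hbar]]$ and $\widehat F\psi/\psi=\hbar^mh+O(\hbar^{m+1})$, then $h$ is the restriction to $C$ of a polynomial.
\end{lem}

\begin{proof}
Under either hypothesis, the coefficients of $\varpi$ are meromorphic on $\Sigma$ and holomorphic on $C\setminus R$. So the same is true of $h$.

Let $a\in R$. By Proposition \ref{p:reg}, $\psi=\cF\varphi$ and $\widehat F\psi=\cF\tilde\varphi$, with $\varphi$ and $\tilde\varphi$ holomorphic at $a$. The leading coefficient $\varphi_0$ does not vanish at $a$, because $\Xi_0(a)\ne0$. By \eqref{eq:F}, $h=\tilde\varphi_m/\varphi_0$, which is holomorphic at $a$. Thus $h$ is a rational function without poles on the smooth affine curve $C$, hence a polynomial.
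\end{proof}

\begin{thm}\label{t:exist}
Let $C$ be any smooth affine plane curve.
\begin{enumerate}
\item If the data are canonical, then $\psi$ is annihilated by a polynomial quantization of $P$. The same holds if they are adapted and $N$ is supported on $\cP$.
\item If in addition $P$ is monic, then $\psi$ is annihilated by exactly one quantum curve.
\item If $N\subset C$, the data are adapted and a polynomial quantization annihilates $\psi$, then the data are canonical.
\end{enumerate}
\end{thm}

\begin{proof}
We have $\widehat P\psi/\psi=O(\hbar)$. Suppose that $Q_0,\dots,Q_{m-1}$ have been chosen so that $F=P+\sum_{j<m}\hbar^{j+1}Q_j$ satisfies
\begin{equation}\label{eq:step}
\widehat F\psi/\psi=\hbar^{m+1}h+O(\hbar^{m+2}).
\end{equation}
By Lemma \ref{l:div} there is a polynomial $Q_m$ equal to $-h$ on $C$. Adding $\hbar^{m+1}Q_m$ to $F$ cancels the leading term. This proves (1).

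The restriction of $Q_m$ to $C$ is forced at each step. If $P$ is monic, it has a unique representative of degree less than $d$ in $y$. This proves (2).

In (3), $\varpi$ is holomorphic on $C\setminus R$ by \eqref{eq:wkb}. Hence $\Xi/\Xi_0$ has no poles on $N$.
\end{proof}

Smoothness cannot be dropped. The obstruction appears at leading order, so it does not depend on how the recursion is defined at the singular points.

\begin{prop}\label{p:sing}
Suppose that $C$ is singular at a point whose preimages $b_1,\dots,b_n\in\Sigma$ do not belong to $D_0$, and that $\Xi_0\not\equiv0$. Then no polynomial quantization of $P$ annihilates $\psi$.
\end{prop}

\begin{proof}
Otherwise \eqref{eq:wkb} gives $d\log(f_0^2\,dx/\eta)=-2Q_0\eta$. The form $\eta$ generates the dualizing sheaf of $C$. Hence $\sum_i\Res_{b_i}Q_0\eta=0$ and $\sum_i\ord_{b_i}\eta=-2\delta$, where $\delta>0$ is the delta invariant of the singularity \cite[Chapter IV]{Se}. Taking residues, we find $\sum_i\ord_{b_i}(f_0^2\,dx)=-2\delta<0$. But by \eqref{eq:psi}, $f_0^2\,dx$ is holomorphic at each $b_i$.
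\end{proof}

\subsection{Bounding the corrections}
Let $V\subset\C[x,y]$ be the space of polynomials $Q$ such that $Q\,dx\wedge dy/P$ has logarithmic poles on a normal crossing compactification of $\C^2\setminus C$. Let $V_0\subset V$ be the subspace on which $Q\eta$ is holomorphic on $\Sigma$. By a \emph{monomial valuation} in $\tilde x=x-x_0$ and $\tilde y=y-y_0$ we mean the following: we give integer weights to $\tilde x,\tilde y$, and assign to a polynomial the least weight of its monomials.

\begin{lem}\label{l:V}
\leavevmode
\begin{enumerate}
\item The map $Q\mapsto Q\eta$ is an isomorphism from $V$ onto $H^0(\Sigma,K_\Sigma(\cP))$.
\item For $Q\in V$ and every monomial valuation, $\val(\tilde x\tilde yQ)\ge\val P$. In particular, the Newton polygon of $xyQ$ lies in that of $P$, and $\deg_yQ\le d-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\overline M$ be a smooth projective compactification of $\C^2$, with boundary $Z$, such that $Z+\overline C$ has simple normal crossings. Then $\overline C\cong\Sigma$, and the Poincar\'e residue gives an exact sequence
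\[
0\to K_{\overline M}(Z)\to K_{\overline M}(Z+\overline C)\to K_\Sigma(\cP)\to0 .
\]
The space of sections of the middle term is $V$, and the residue of $Q\,dx\wedge dy/P$ is $\pm Q\eta$. By the degeneration of the logarithmic Hodge spectral sequence \cite{De}, $H^j(K_{\overline M}(Z))$ is a subquotient of $H^{j+2}(\C^2,\C)=0$. This proves (1).

A non-trivial monomial valuation is a multiple of the order of vanishing along a toric divisor in some birational model. Along this divisor $d\tilde x\wedge d\tilde y/\tilde x\tilde y$ has a pole of order exactly one. A logarithmic form has at most a simple pole along any divisor of any model. So the ratio $\tilde x\tilde yQ/P$ of the two forms has non-negative valuation, which is (2).
\end{proof}

Let $p$ be a puncture. Put $x_p=x-x(p)$ if $x(p)$ is finite and $x_p=x$ otherwise, and define $y_p$ likewise. Let $\val_p$ be the monomial valuation in $x_p,y_p$ with weights $\ord_px_p$ and $\ord_py_p$. Put $\kappa_p=-\ord_p(x_py_p)$.

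\begin{defn}\label{d:tame}
The puncture $p$ is \emph{tame} if $\kappa_p\ge0$ and $\ord_p(y_pP_y)=\val_pP$.
\end{defn}

The first condition says that $y_p\,dx$ has a pole at $p$. The second says that $p$ comes from a simple root of an edge polynomial of the Newton polygon of $P$ in $x_p,y_p$. All punctures are tame, with $\kappa_p>0$, in the following cases:
\begin{itemize}
\item hyperelliptic curves $y^2=u(x)$, with $u$ a square-free polynomial;
\item smooth curves $y^r=x^s+(\text{terms of lower weighted degree})$;
\item smooth projective plane curves, in generic affine coordinates.
\end{itemize}
At a tame puncture,
\begin{equation}\label{eq:ordeta}
\ord_p\eta=-1-\kappa_p-\val_pP .
\end{equation}

\begin{thm}\label{t:newton}
Suppose that all punctures are tame and that the data are canonical. Then there is a unique $Q\in V[[\hbar]]$ such that $\widehat{P+\hbar Q}$ annihilates $\psi$. This operator is a quantum curve. At each puncture with $\kappa_p>0$,
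\begin{equation}\label{eq:resQ}
\Res_pQ\eta=\alpha_p+\tfrac12\ord_p\eta .
\end{equation}
\end{thm}

\begin{proof}
Fix $p\in\cP$, and define the order of a series in $\hbar$ as the infimum of the orders of its coefficients. Since $\varpi$ has at most a simple pole at $p$, the operator $\partial_x+t$ raises the order by at least $-\ord_px_p=\ord_py_p+\kappa_p$.

Weyl ordering commutes with translations of $x$ and $y$. So for $G\in\C[x,y]$ we may compute $\widehat G\psi/\psi$ by writing $G$ in terms of $x_p,y_p$ and replacing $y_p$ by $y_p+\hbar(\partial_x+t)$. The terms with $n$ factors $\hbar(\partial_x+t)$ then have order at least $\val_pG+n\kappa_p$. For $G=P$, the term with $n=0$ vanishes on $C$. For $G\in V$, we have $\val_pG\ge\val_pP+\kappa_p$ by Lemma \ref{l:V}. Therefore
\[
\ord_p\big(\widehat F\psi/\psi\big)\ge\val_pP+\kappa_p\qquad\text{for all }F\in P+\hbar V[[\hbar]] .
\]
Now repeat the induction in the proof of Theorem \ref{t:exist}. If $Q_0,\dots,Q_{m-1}\in V$, this estimate and \eqref{eq:ordeta} show that, for the function $h$ in \eqref{eq:step}, $h\eta$ has at most simple poles at the punctures. It has no other poles, by Lemma \ref{l:div}. By Lemma \ref{l:V}, there is a unique $Q_m\in V$ equal to $-h$ on $C$, and $\deg_yQ_m\le d-1$.

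Finally, multiply the equation $\widehat{P+\hbar Q}\,\psi/\psi=0$ by $\eta/\hbar$. By \eqref{eq:symbol} and the estimates above, $\varpi+\frac12d\log P_y+Q\eta$ has order at least $\kappa_p-1$ at $p$. If $\kappa_p>0$ its residue vanishes, and \eqref{eq:res} gives \eqref{eq:resQ}.
\end{proof}

\subsection{Reconstructing WKB}

\begin{thm}\label{t:wkb}
Suppose that all punctures are tame, and let $Q\in V[[\hbar]]$ be arbitrary. Then the WKB solution of $\widehat{P+\hbar Q}$ is the non-perturbative wave-function of some canonical data. These data are related to the residues and periods of the WKB differential $\varpi$ by \eqref{eq:res} and \eqref{eq:periods}.
\end{thm}

\begin{proof}
Given canonical data, let $Q'\in V[[\hbar]]$ be the series of Theorem \ref{t:newton}, and let $\varpi'$ be the corresponding differential. We adjust the data order by order until $Q'=Q$.

At order zero, take $\alpha_{p,0}=\Res_pQ_0\eta-\frac12\ord_p\eta$. These numbers add up to $1-\hat g$. Take any $\mu_0$ and an adapted $\nu_0$. By \eqref{eq:wkb}, $\varpi_0-\varpi_0'=(Q_0'-Q_0)\eta$, and by \eqref{eq:res} this form has no residues. So it equals $2\pi i\,c\cdot v$ for some $c\in\C^{\hat g}$. Replacing $(\mu_0,\nu_0)$ by $(\mu_0+c,\nu_0-\tau c)$ multiplies $\Xi_0$ by a constant times $\exp(2\pi i\,c\cdot\int^zv)$. The new data are still adapted, and now $Q_0'=Q_0$.

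Let $m\ge1$, and suppose that $Q_j'=Q_j$ for $j<m$. By \eqref{eq:wkb},
\[
\varpi_m-\varpi_m'=(Q_m'-Q_m)\eta\in H^0(\Sigma,K_\Sigma(\cP)),
\]
so the residues of this form at the punctures add up to zero. We now change $\alpha_{p,m}$ and $\mu_m$, and let $\nu$ follow as in Lemma \ref{l:can}. This does not affect $\varpi_j'$ or $Q_j'$ for $j<m$. By \eqref{eq:res} and \eqref{eq:periods}, it allows us to cancel all the residues and all the $\cA$-periods of $\varpi_m-\varpi'_m$. The form then vanishes, so $Q_m'=Q_m$.
\end{proof}

The case $Q=0$ answers a question of \cite{BCD}: the recursion does reconstruct the WKB solution of the uncorrected operator, at the price of $\hbar$-dependent characteristics. If instead we insist that $\mu$ be uncorrected, we obtain the operator predicted in \cite{GZ}.

\begin{cor}\label{c:can}
Suppose that all punctures are tame. There is exactly one $H\in P+\hbar^2V_0[[\hbar]]$ such that $\widehat H$ annihilates a canonical wave-function with $\mu$ independent of $\hbar$. This $H$ is even in $\hbar$. The vectors $\mu$ and $\nu_0$ are half-integral, and $\alpha_p=-\frac12\ord_p\eta$ whenever $\kappa_p>0$.
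\end{cor}

\begin{proof}
By Theorem \ref{t:wkb} and \eqref{eq:periods}, the condition on $H$ is that $\varpi_m$ has no $\cA$-periods for $m\ge1$. A holomorphic differential is determined by its $\cA$-periods, and these can be prescribed freely. So \eqref{eq:wkb} determines $Q_m\in V_0$ recursively. Since $f_0=P_y^{-1/2}$ has monodromy $\pm1$, the vectors $\mu$ and $\nu_0$ are half-integral. The value of $\alpha_p$ follows from \eqref{eq:resQ}.

Let $H^-(\hbar)=H(-\hbar)$, and let $\varpi^-$ be its WKB differential. Let $\chi$ be the WKB solution of $\widehat H$, and let $\chi^*$ be that of $\widehat{H^-}$ with $\hbar$ replaced by $-\hbar$. Transposition changes the sign of $\hat y$ in a Weyl ordered operator, so $\widehat H^{\,t}\chi^*=0$. Lagrange's identity reads
\[
\chi^*\widehat H\chi-\chi\widehat H^{\,t}\chi^*=\hbar\,\partial_x(\chi\chi^*\,\Gamma),
\]
where $\Gamma=P_y+O(\hbar)$ has coefficients meromorphic on $\Sigma$. Hence $\varpi(\hbar)+\varpi^-(-\hbar)=-d\log\Gamma$, and the coefficients of positive order of this form are exact. So $H^-$ satisfies the same period conditions as $H$, and $H^-=H$ by uniqueness.
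\end{proof}

\begin{rem}
Suppose that there is a single puncture $p$, and write $N=q_1+\dots+q_{\hat g}$ with $\hat g\ge1$. By Lemma \ref{l:mono}, the characteristics attached to a given operator do not depend on $N$, modulo integers. So $\Xi(q_1)=0$ for all generic $N$, with the same $\mu$ and $\nu$. At $z=q_1$ we have $\int_D=\sum_{i\ge2}\int_{q_i}^p$. Letting $q_2,\dots,q_{\hat g}$ tend to $p$, we find that \eqref{eq:Xi} vanishes when $\int_D$ is set to zero. This is the vanishing of the closed non-perturbative partition function required in \cite{GZ}. Thus Lemma \ref{l:can} selects a particular solution of their equation.
\end{rem}

\section{The Weierstrass spectral curve}\label{s:wei}

Let $P=y^2-u(x)$, with $u=4x^3-g_2x-g_3$ and $\Delta=g_2^3-27g_3^2\neq0$. We parametrize the curve by $x=\wp(z)$ and $y=\wp'(z)$. The wave-function of \cite{BCD} has $D_0=N=[0]$ and $\mu=\nu=\frac12$, without corrections in $\hbar$. We use these data for all $g_2,g_3$. They are adapted, since $\Xi_0$ is the odd theta function, but in general they are not canonical.

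\begin{thm}\label{t:wei}
The wave-function $\psi$ is annihilated by a unique quantum curve, namely
\begin{equation}\label{eq:wei}
\hbar^2\frac{d^2}{dx^2}-(4x^3-g_2x-g_3)+\frac{\hbar^2\epsilon}{1-\epsilon x}\,\frac d{dx}+c+\frac{bx}{1-\epsilon x},
\end{equation}
expanded in powers of $\hbar$. Here $\epsilon,b,c\in\hbar^2\C[[\hbar^2]]$, and modulo $\hbar^4$,
\begin{equation}\label{eq:lead}
\epsilon=\frac{81g_3^2}{4\Delta^2}\,\hbar^2,\qquad b=-\frac{9g_3}{\Delta}\,\hbar^2,\qquad c=-\frac{g_2^2}{2\Delta}\,\hbar^2 .
\end{equation}
\end{thm}

\begin{proof}
Since $N$ is supported on the puncture, Theorem \ref{t:exist} gives a unique quantum curve. Write it as
\[
\mathcal D+A\,\partial_x+B,\qquad \mathcal D=\hat y^2-u,\qquad A\in\hbar^2\C[x][[\hbar]],\quad B\in\hbar\,\C[x][[\hbar]].
\]
In this section $B$ denotes this series, and primes denote derivatives in $x$. Up to a constant, $\psi=e^{S/\hbar}y^{-1/2}\phi$ with $\phi=\Xi/\Xi_0=1+\hbar\phi_1+\cdots$. By Lemma \ref{l:mono} the $\phi_m$ are elliptic functions, and they have at most simple poles at $z=0$. Let $\phi_\pm(z)=\phi(\pm z)$. Both series $\psi_\pm=e^{\pm S/\hbar}y^{-1/2}\phi_\pm$ solve the equation.

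\emph{Parity.} For $2g-2+n>0$, the sum of $W_{g,n}$ over the two sheets in one variable is a form on $\mathbb P^1$. It is holomorphic by the loop equation with $l=1$, so it vanishes. Hence $\int_0^{-z}$ acts on $W_{g,n}$ as $-\int_0^z$. Replacing $k$ by $-k$ in \eqref{eq:Xi} gives $\phi(-z;\hbar)=\phi(z;-\hbar)$, so that $\psi_-(\hbar)=\psi_+(-\hbar)$. By uniqueness, $A$ and $B$ are even in $\hbar$.

\emph{The coefficient $A$.} Consider the Wronskian
\[
\cW=\tfrac12(\psi_-\,\hat y\psi_+-\psi_+\,\hat y\psi_-)=\phi_+\phi_-+\frac\hbar{2y}(\phi_-\phi_+'-\phi_+\phi_-').
\]
It satisfies $\cW=1+O(\hbar)$ and $\hbar^2\cW'=-A\cW$. So $\log\cW$, and hence $\cW$, is polynomial in $x$ at each order. Let $\beta=\Res_{z=0}\phi\,dz$, which is $O(\hbar)$. As $z\to0$ we have $\cW=-\beta^2z^{-2}+O(z^{-1})$. Therefore
\[
\cW=w_0(1-\epsilon x),\qquad w_0=1+O(\hbar),\qquad \epsilon=\beta^2/w_0,
\]
and $A=\hbar^2\epsilon/(1-\epsilon x)$.

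\emph{The coefficient $B$.} Eliminating $A$ between the equations for $\psi_+$ and $\psi_-$ gives
\[
2B\cW=\hat y\psi_-\cdot\mathcal D\psi_+-\hat y\psi_+\cdot\mathcal D\psi_- .
\]
We compute
\begin{equation}\label{eq:Dpsi}
\mathcal D\psi_\pm=e^{\pm S/\hbar}y^{-1/2}\Big(\pm2\hbar y\phi_\pm'+\hbar^2y^{1/2}(y^{-1/2}\phi_\pm)''\Big).
\end{equation}
The bracket is $O(z^{-2})$, while $\hat y\psi_\pm=e^{\pm S/\hbar}y^{-1/2}\,O(z^{-4})$. So $B\cW=O(z^{-3})$. Being polynomial in $x$ at each order, $B\cW$ has degree at most one. This proves \eqref{eq:wei}, and parity shows that $\epsilon,b,c\in\hbar^2\C[[\hbar^2]]$.

\emph{Leading terms.} Let $b_2,c_2$ be the coefficients of $\hbar^2$ in $b,c$. By \eqref{eq:Dpsi}, the order $\hbar^2$ of the equation is $2y\phi_1'+y^{1/2}(y^{-1/2})''+c_2+b_2x=0$. Since $u''=24x$, this can be written as
\[
2\,d\phi_1=\frac5{24}\,d\Big(\frac{u'}{y^3}\Big)+\frac{x\,dx}{y^3}-\frac{c_2+b_2x}{y}\,dx .
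\]
With $T=36g_3x^2-2g_2^2x-6g_2g_3$, one checks that
\[
d\Big(\frac Ty\Big)=2\Delta\,\frac{x\,dx}{y^3}+\frac{18g_3x+g_2^2}{y}\,dx .
\]
Now $\phi_1$ is elliptic, and no non-trivial combination of $dx/y$ and $x\,dx/y$ is exact. Hence $c_2+b_2x=-(18g_3x+g_2^2)/(2\Delta)$, and
\[
\phi_1=\frac{T}{4\Delta y}+\frac{5u'}{48y^3}+\text{const}.
\]
So $\beta=-9g_3\hbar/(2\Delta)+O(\hbar^2)$, and \eqref{eq:lead} follows.
\end{proof}

Expanding the geometric series in \eqref{eq:wei} at $g_2=0$, $g_3=4$ gives the following.

\begin{cor}
Conjecture 6.1 of \cite{BCD} holds. For $y^2=4(x^3-1)$, the quantum curve is
\[
\hbar^2\frac{d^2}{dx^2}-4(x^3-1)+\sum_{i\ge2}\hbar^{2i}A_{2i}(x)\frac d{dx}+\sum_{j\ge1}\hbar^{2j}B_{2j}(x),
\]
where $A_{2i}$ and $B_{2j}$ are polynomials of degree exactly $i-2$ and $j$:
\[
A_{2i}=\frac{x^{i-2}}{576^{\,i-1}}+\cdots,\qquad B_{2j}=\frac{x^j}{12\cdot576^{\,j-1}}+\cdots .
\]
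\end{cor}

The leading terms $1/576$, $x/12$ and $x^2/6912$ of $A_4$, $B_2$ and $B_4$ agree with the computer calculation in \cite{BCD}.

\begin{rem}
When $\epsilon\ne0$, the operator \eqref{eq:wei} has the shape of the Painlev\'e I Lax operator found by Iwaki \cite{Iw}, with an apparent singularity at $x=1/\epsilon$. The polynomials of growing degree appear because this point tends to infinity as $\hbar\to0$. For canonical data it lies exactly at infinity. In that case $V=\C$, and Corollary \ref{c:can} recovers the Weierstrass quantum curve of \cite{GZ}.
\end{rem}

\section{Curves in $\C^*\times\C^*$}\label{s:toric}

Now let $P$ be an irreducible Laurent polynomial in $X=e^x$ and $Y=e^y$, with two-dimensional Newton polygon and smooth zero locus $C\subset\C^*\times\C^*$. We define $\Sigma$, $\cP$, $R$, $\eta$ and $\psi$ as before, using local branches of $x$ and $y$; note that $P_y=Y\partial_YP$. The series $f=e^{-S/\hbar}\psi$ does not depend on the branches. Weyl ordering now produces difference operators:
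\[
\widehat{X^mY^n}=e^{m\hat x+n\hat y}=e^{mn\hbar/2}\,X^m\,e^{n\hbar\partial_x}.
\]

\begin{thm}\label{t:toric}
Theorem \ref{t:exist}(1) holds, with Laurent polynomials $Q_m$.

Suppose moreover that the Newton polygon has no horizontal edge, and that its edge polynomials have simple roots in $\C^*$. Let $V$ be the span of the monomials in the polygon, with one fixed vertex omitted, and let $V_0$ be the span of the interior monomials. Then, for canonical data, there is a unique $Q\in V[[\hbar]]$ with $\widehat{P+\hbar Q}\,\psi=0$. Theorem \ref{t:wkb} and Corollary \ref{c:can} also hold, with $\kappa_p=0$ for all $p$.
\end{thm}

Horizontal edges can always be removed by a change of framing $X\mapsto XY^k$.

\begin{proof}
Sections \ref{s:wave} and \ref{s:local} use only $dx$ and the germs of $x,y$ at $R$, so they apply unchanged. Taylor's formula gives
\begin{equation}\label{eq:shift}
\frac{\widehat{X^mY^n}\chi}{\chi}=X^mY^n\exp\Bigg(\frac{mn\hbar}2+\sum_{j\ge1}\frac{(n\hbar)^j}{j!}\,\partial_x^{\,j-1}\Big(t+\frac n{j+1}\frac{dy}{dx}\Big)\Bigg).
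\end{equation}
Hence \eqref{eq:symbol} and \eqref{eq:wkb} still hold, and $\widehat F\psi/\psi$ has single-valued meromorphic coefficients. Under $\cF$, the shift $e^{n\hbar\partial_x}$ becomes multiplication by $e^{ny}$. Multiplication by $e^{mx}$ becomes a Cauchy integral of \eqref{eq:resolvent}. Both preserve regularity, so Lemma \ref{l:div} and Theorem \ref{t:exist}(1) follow as before.

Under the additional hypotheses, take for $\overline M$ a smooth toric surface whose fan refines the normal fan of the polygon. Then $\overline C$ meets the toric boundary $Z$ transversally, and $K_{\overline M}(Z)$ is trivial. The sections of $K_{\overline M}(Z+\overline C)$ are the Laurent polynomials supported in the polygon. Since $H^1(\mathcal O_{\overline M})=0$, the residue sequence shows that $Q\mapsto Q\eta$ maps them onto $H^0(K_\Sigma(\cP))$, with kernel $\C P$. So Lemma \ref{l:V}(1) holds for $V$, and as usual the interior monomials give the holomorphic differentials.

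At a puncture $p$, let $\val_p$ be the monomial valuation with weights $\ord_pX$ and $\ord_pY$. As no edge is horizontal, $\ord_pX\ne0$, so $dx$ has a simple pole at $p$. Thus $\partial_x$ preserves holomorphic germs at $p$, and $t$ and $dy/dx$ are holomorphic there. By \eqref{eq:shift}, $\ord_p(\widehat F\psi/\psi)\ge\val_pP$ for all $F\in P+\hbar V[[\hbar]]$. As the roots are simple, $\ord_p\eta=-1-\val_pP$. These are the two estimates used in the proof of Theorem \ref{t:newton}, with $\kappa_p=0$.

The proofs of Theorem \ref{t:wkb} and Corollary \ref{c:can} then apply without change. For the latter, Lagrange's identity follows from
\[
\chi^*\widehat G\chi-\chi\widehat G^{\,t}\chi^*=(e^{n\hbar\partial_x}-1)\big(\chi\widehat G^{\,t}\chi^*\big),\qquad G=X^mY^n .\qedhere
\]
\end{proof}

\section{Conclusion and open questions}\label{s:conc}

We have shown that the topological recursion yields a polynomial quantization of an affine plane curve when the curve is smooth, and that it does not when the curve is singular and the base divisor avoids the singularities. For tame punctures we obtained a correspondence in both directions between canonical wave-functions and the operators $\widehat{P+\hbar Q}$, $Q\in V[[\hbar]]$. Several questions remain.

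\begin{itemize}
\item At a puncture that is not tame we have no bound on the degrees of the corrections, and Theorem \ref{t:newton} is false as stated. For $P=xy^2-1$ one has $R=\emptyset$, $V=\C y$ and $\psi=x^\beta e^{2\sqrt x/\hbar}$, where $\beta$ depends on the weights. An operator $\widehat{P+\hbar Q}$ with $Q\in V[[\hbar]]$ annihilates $\psi$ only if $\beta\in\{0,-\frac12\}$. The recursion should presumably include a residue at such a puncture, and one would then need an analogue of Proposition \ref{p:reg} there.
\item Proposition \ref{p:sing} does not exclude constructions in which the base divisor meets the singular points. This case is relevant for $A$-polynomials of knots, which may be singular.
\item Theorem \ref{t:wkb} identifies the characteristics with quantum periods, which are expected to be governed by the Nekrasov--Shatashvili free energy \cite{ACDKV}. We have not addressed the enumerative interpretations of this free energy and of the corrected coefficients that are conjectured in \cite{GZ}.
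\item We have not studied the Borel summability of the series $Q$, $\nu$ and $\psi$.
\end{itemize}

\end{document}
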